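# Quantitative unique continuation for real parabolic equations in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Background and results

Camliyurt and Kukavica consider real, spatially periodic solutions of
$$u_t-\Delta u=w\cdot\nabla u+vu,\qquad |v|\le M_0,\quad |w|\le M_1,\tag{1}$$
whose Dirichlet quotient $\|\nabla u(t)\|_2^2/\|u(t)\|_2^2$ is at most $q_0$. The order of vanishing at a point is the supremum of those $d$ for which $\|u\|_{L^2(Q_r)}=O(r^{d+(n+2)/2})$ on backward parabolic cylinders. They bound it by $C(M_0^{2/3}+M_1^2)$ and ask whether $C(M_0^{1/2}+M_1)$ holds.

We answer this in every dimension. **The conjectured bound is true for $n=1$. It is false for every $n\ge2$, where their bound is optimal in both terms.** The one-dimensional theorem allows a merely measurable diffusion coefficient. It also determines the critical exponent in the one-dimensional control problem of Fernández-Cara and Zuazua.

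### Previous results

- In the elliptic case the exponent $2/3$ is due to Bourgain and Kenig (2005). Meshkov (1991) showed it is optimal for *complex* potentials, and Davey (2014) treated complex drifts. The exponent $1/2$ is known for $C^1$ potentials, in terms of the $C^1$ norm (Bakri; Zhu).
- For real *elliptic* equations in the plane with $w=0$, Logunov, Malinnikova, Nadirashvili and Nazarov obtained $1/2$, and Landis' conjecture, up to logarithms. Filonov and Krymskii found real Meshkov-type solutions on half-cylinders of dimension at least three.
- Fernández-Cara and Zuazua (2000) bounded the heat observability constant by $\exp C(1+T^{-1}+TM_0+M_0^{2/3})$. They proved null controllability for nonlinearities $o(|s|\log^{3/2}|s|)$, and showed that it can fail for growth $|s|\log^p|s|$ with any $p>2$. To my knowledge the gap has remained open even for $n=1$. Le Balc'h (2020) reached $p<2$ in large time under sign conditions. Duyckaerts, Zhang and Zuazua (2008) proved optimality of $2/3$ for systems in even dimensions.
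- Alessandrini and Escauriaza (2008) proved one-dimensional null controllability for measurable, *time-independent* coefficients.

These attributions are from memory. I also have an uncertain recollection of a 2026 announcement, by Frank and Ivanisvili, of real counterexamples to Landis' conjecture for $n\ge3$. I therefore claim no priority for the stationary, drift-free case of Theorem C. The new results are Theorem A, Corollary B, and the planar and drift cases of Theorem C.

### One dimension

Consider, with real bounded measurable coefficients depending on $(x,t)$,
$$u_t=(au_x)_x+wu_x+vu,\qquad \Lambda^{-1}\le a\le\Lambda,\tag{2}$$
and put $K=1+\|v\|_\infty^{1/2}+\|w\|_\infty$. Solutions are continuous weak solutions.

**Theorem A.** There is $A=A(\Lambda)\ge2$ with the following property. If $N\ge AK$ is an integer and $u$ is a bounded solution of (2) on $\mathbb R\times[-A/N,0]$, then for $0<r\le1$,
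$$\sup_{|x|\le1}|u(x,0)|\le (2/r)^{AN}\sup_{|x|\le r}|u(x,0)|+e^{-N}\|u(\cdot,-A/N)\|_\infty .$$

**Corollary B.** The following hold with constants depending only on $\Lambda$ and, where it appears, a nonempty open interval $\omega\subset(0,1)$.

1. Let $u\not\equiv0$ be a $2\pi$-periodic solution of (2) with Dirichlet quotient at most $q_0$ on $[-T,0]$. Its order of vanishing at any $(x_0,0)$ is at most $C(K+\sqrt{q_0}+T^{-1})$.
2. Let $u$ be a bounded solution on $\mathbb R\times(-T,0]$. If $u(\cdot,0)$ vanishes to infinite order at a point, then $u(\cdot,0)\equiv0$. The same conclusion holds if $T=\infty$ and $u(x,0)=O(e^{-CKx})$ as $x\to+\infty$.
3. Every solution on $(0,1)\times(0,T]$ with zero Dirichlet data satisfies
$$\|u(T)\|_\infty\le e^{C(K+1/T)}\|u\|_{L^1(\omega\times(0,T))}.$$
4. Let $f\in C^1(\mathbb R)$, $f(0)=0$, and $f(s)=o(|s|\log^2|s|)$ as $|s|\to\infty$. For every $T>0$ and $y_0\in L^\infty(0,1)$ there is a bounded control $h$ such that the Dirichlet problem
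$$y_t-(ay_x)_x+f(y)=h1_\omega,\qquad y(0)=y_0,$$
has a bounded solution with $y(T)=0$.

By the counterexamples of Fernández-Cara and Zuazua, the exponent $2$ in part 4 cannot be increased.

### Higher dimensions

**Theorem C.** Let $n\ge2$. All functions below are real, and they are independent of time if $n\ge3$.

1. There are $c,C,q_0>0$, depending only on $n$, such that for all $M_0,M_1\ge C$ some equation (1) has a nontrivial classical solution on $\mathbb T^n\times\mathbb R$ with Dirichlet quotient at most $q_0$ and order of vanishing at least $c(M_0^{2/3}+M_1^2)$ at every point $(0,t)$.
2. Some equation (1) on $\mathbb R^n\times\mathbb R$, with $w=0$ and $v$ smooth and bounded, has a nontrivial solution with $|u|\le Ce^{-|x|^{4/3}}$. With $v$ constant and $w$ smooth and bounded, one can have $|u|\le Ce^{-|x|^2}$.

Thus the real Landis conjecture fails for $n\ge3$, and the planar elliptic theorem fails for parabolic equations with time-dependent potentials.

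## 2. Proof of Theorem A

We reconstruct $u(x,0)$, up to a small error, from $N$ values in $[0,r]$. A crude determinant estimate gives one well-conditioned interpolation problem. Total positivity of the heat kernel, which is where reality enters, transfers its bounds to the interpolation problem we need.

Constants in this section depend only on $\Lambda$. They do not depend on $A$, which is chosen last.

### 2.1. Classical facts

We may assume that the coefficients are smooth with bounded derivatives. Indeed, the solutions with mollified coefficients and the same initial datum converge locally uniformly to $u$, by the energy and Hölder estimates and uniqueness of bounded solutions.

Let $\Gamma(x,t;y,s)$ be the fundamental solution, and $\Gamma^J$ the Dirichlet kernel of an interval $J$. Aronson's estimates [1], after scaling and use of the semigroup property, give
$$\Gamma(x,t;y,s)\le \frac{C}{\sqrt{t-s}}\exp\Big(CK^2(t-s)-c\frac{(x-y)^2}{t-s}\Big).\tag{3}$$
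For $J=(\xi-3h,\xi+3h)$ with $h\le1/K$, they also give
$$\Gamma^J(x,t;y,s)\ge c_\sigma/h\quad\text{if } |x-\xi|,|y-\xi|\le2h,\quad \sigma\le \frac{t-s}{h^2}\le\frac1\sigma.\tag{4}$$

For increasing $p$-tuples $X,Y$, the determinant $\det\Gamma(x_i,t;y_j,s)$ is the Dirichlet kernel of the $p$-particle equation in the chamber $\{x_1<\dots<x_p\}$ (Karlin–McGregor [2]). Indeed, it solves that equation, vanishes on the walls, and has initial value $\delta_Y$ in the chamber. It therefore has the semigroup property on the chamber. By the maximum principle it is positive, and
$$\det\Gamma(x_i,t;y_j,s)\ge\prod_i\Gamma^{J_i}(x_i,t;y_i,s)\tag{5}$$
for disjoint intervals $J_1<\dots<J_p$ with $x_i,y_i\in J_i$. A kernel whose ordered minors are all positive is called *strictly totally positive* (STP).

We also use Kellogg's theorem [3]. A continuous symmetric STP kernel on a compact interval has infinitely many positive eigenvalues, all simple, and for every $N$ its first $N$ eigenfunctions form a Chebyshev system in the interior. Consequently, a continuous function orthogonal to these $N$ eigenfunctions has at least $N$ distinct interior zeros.

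Put $P(x,y)=\Gamma(x,0;y,-1/N)$. Since $N\ge K$, (3) gives
$$P(x,y)\le e^{C_0N-c_0Ny^2}\qquad(|x|\le2).\tag{6}$$
Fix an integer $b\ge3$ such that the integral of the right side over $[b,\infty)$ is at most $e^{-4N}$ for all $N\ge1$.

### 2.2. Comparison of interpolation problems

Fix $x$. For increasing $N$-tuples $X,Y$ with $x_N<x$, define
$$z_{X,Y}(y)=P(x,y)-\sum_{i=1}^N\beta_i(X,Y)P(x_i,y)$$
by requiring that $z_{X,Y}$ vanish on $Y$. Write $Y<Y'$ if every point of $Y$ is to the left of every point of $Y'$.

**Lemma 1.**

- (a) $0<z_{X,Y}(y)\le P(x,y)$ for $y>y_N$.
- (b) If $Y<Y'$, then $|\beta_i(X,Y)|\le|\beta_i(X,Y')|$ for all $i$.
- (c) If $X^0<X$, then $|z_{X,Y}|\le|z_{X^0,Y}|$ on $\mathbb R$.

The sliding argument below is modelled on comparison theorems for Descartes systems (P. W. Smith; Borwein–Erdélyi).

*Proof.* Suppose $g=\sum_{i=1}^{p+1}c_iP(\xi_i,\cdot)$, with increasing $\xi_i$, vanishes at $\eta_1<\dots<\eta_p$. Then
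$$g(y)=c_{p+1}\frac{\det P(\xi_1,\dots,\xi_{p+1};\eta_1,\dots,\eta_p,y)}{\det P(\xi_1,\dots,\xi_p;\eta_1,\dots,\eta_p)}.$$
This gives a sign rule: if $c_{p+1}>0$, then the $c_i$ alternate strictly in sign and $g(y)$ has the sign of $\prod_j(y-\eta_j)$. In particular $(-1)^{N-i}\beta_i>0$, and $z_{X,Y}$ has the sign of $\prod_j(y-y_j)$.

(a) Let $z_p$ be defined using only the first $p$ points of $X$ and of $Y$, so that $z_0=P(x,\cdot)$. Then $z_{p-1}-z_p$ is a combination of $P(x_1,\cdot),\dots,P(x_p,\cdot)$ with positive last coefficient, and it vanishes at $y_1,\dots,y_{p-1}$. It is therefore positive for $y>y_N$. Sum over $p$.

(b) First take $Y=(y_0,\dots,y_{N-1})$ and $Y'=(y_1,\dots,y_N)$. The function
$$z_{X,Y}-z_{X,Y'}=\sum_i(\beta_i'-\beta_i)P(x_i,\cdot)$$
vanishes at $y_1,\dots,y_{N-1}$ and is positive at $y_N$. Hence $(-1)^{N-i}(\beta_i'-\beta_i)>0$, so $|\beta_i'|>|\beta_i|$. The general case follows by $N$ such slides.

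(c) First take $X^0=(x_0,\dots,x_{N-1})$ and $X=(x_1,\dots,x_N)$. Then $z_{X^0,Y}-z_{X,Y}$ is a combination of $P(x_0,\cdot),\dots,P(x_N,\cdot)$ that vanishes on $Y$ and has last coefficient $\beta_N(X,Y)>0$. It thus has the same sign as $z_{X,Y}$ everywhere. Again slide $N$ times. ∎

### 2.3. One well-conditioned problem

**Lemma 2.** Let $I\subset[-2,2]$ be a closed interval of length $r\in(0,1]$. There are increasing $N$-tuples $X\subset I$ and $Y'\subset[b,b+1]$ such that all entries of $(P(x_i,y_j'))^{-1}$ have modulus at most $(2/r)^{CN}$.

*Proof.* Let $D_p$ be the largest $p\times p$ minor of $P$ on $I\times[b,b+1]$. By (6), $D_N\le e^{CN^2}$. We claim that
$$D_{2N}\ge(r/2)^{CN^2}.\tag{7}$$

Consider the boxes
$$\mathcal B(\xi,h)=\prod_{i=1}^{2N}(\xi+10ih-h,\ \xi+10ih+h)\subset[\xi,\xi+30Nh]^{2N}.$$
Start at time $-1/N$ with $\xi=b$ and $h=h_0=1/(30N)$. First move $\xi$ to $\min I$ in $30N(b+2)$ equal steps. Then repeatedly multiply $h$ by $1-1/(20N)$ until $30Nh\le r$. There are at most $CN\log(2/r)$ steps in all.

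Give each shrinking step the duration $h^2$. These durations sum to at most $20Nh_0^2<1/(2N)$. Divide the rest of the total time $1/N$ equally among the translation steps, so that each has duration comparable to $h_0^2$.

In each step, the old and new $i$th intervals lie within $2h$ of the old centre $\xi+10ih$. By (4) and (5), the chamber kernel is at least $(c/h)^{2N}$ between consecutive boxes. A box has volume $(2h)^{2N}$. Apply the semigroup property, integrating only over the intermediate boxes. Each step contributes a factor at least $c^{2N}$, which proves (7).

Since $\prod_{p=N+1}^{2N}D_{p-1}/D_p=D_N/D_{2N}$, some $p\in(N,2N]$ satisfies $D_{p-1}/D_p\le(2/r)^{CN}$. Take a matrix attaining $D_p$. By Cramer's rule its inverse $B$ satisfies $|B_{ij}|\le D_{p-1}/D_p$, and $B_{ij}$ has sign $(-1)^{i+j}$.

Deleting the last row and column of this matrix produces a matrix whose inverse has entries $B_{ij}-B_{ip}B_{pj}/B_{pp}$. Both terms and their difference have sign $(-1)^{i+j}$, so the moduli do not increase. Repeat until the size is $N$. ∎

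Now fix $x\in(r,1]$. Choose $X\subset[0,r]$ and $X^0\subset[-2,-1]$ by Lemma 2. For **every** increasing $N$-tuple $Y\subset(-\infty,b)$, Lemma 1(b), Lemma 2 and (6) give
$$\sum_i|\beta_i(X,Y)|\le(2/r)^{CN},\qquad \sum_i|\beta_i(X^0,Y)|\le e^{CN}.\tag{8}$$
Lemma 1(c) and (6) then give a bound independent of $r$:
$$|z_{X,Y}(y)|\le e^{C_1N-c_0Ny^2}.\tag{9}$$
Fix $R\ge b$ such that the integral of the right side over $(-\infty,-R]$ is at most $e^{-4N}$ for all $N\geq1$. Put $J=[-R,b]$.

### 2.4. Solutions are nearly $N$-dimensional

Let $\psi=\nu y^2/|t|$ for $t<0$, with $\nu=\nu(\Lambda)>0$ small, and write $f=e^{-\psi}u$. Define
$$H:L^2(\mathbb R)\to L^2(J),\qquad f(\cdot,-A/N)\mapsto u(\cdot,-1/N)|_J.$$
Its kernel is $\Gamma(y,-1/N;\eta,-A/N)e^{\nu N\eta^2/A}$. For small $\nu$, (3) shows that $H$ is Hilbert–Schmidt and that $HH^*$ has a continuous kernel. That kernel is STP by the Cauchy–Binet formula.

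**Lemma 3.** The singular values of $H$ satisfy $s_{N+1}\le(CA^{-c})^N$.

*Proof.* We use the volume method of Constantin, Foias and Temam. By density it suffices to work with smooth compactly supported initial data. Integration by parts gives
$$\langle f_t,f\rangle=-\int af_y^2-\int(\psi_t-a\psi_y^2)f^2+\int w(f_y+\psi_yf)f+\int vf^2.$$
For $\nu\le1/(8\Lambda)$ we have $\psi_t-a\psi_y^2\ge\nu y^2/(2t^2)$. Hence
$$\langle f_t,f\rangle\le-c\int\Big(f_y^2+\frac{y^2}{t^2}f^2\Big)+CK^2\|f\|_2^2.$$

Let $G(t)$ be the Gram determinant of $N$ such functions. While $G>0$, we have $\frac12(\log G)'=\sum_j\langle\partial_tf_j,f_j\rangle$, where the $f_j$ are constant linear combinations that are orthonormal at the given instant. The first $N$ eigenvalues of $-\partial_y^2+y^2/t^2$ sum to $N^2/|t|$. Therefore
$$\tfrac12(\log G)'\le-cN^2/|t|+CNK^2.$$
If $G$ vanishes at some time, it remains zero.

Since $AK^2\le N^2$, the evolution from $-A/N$ to $-1/N$ multiplies $N$-dimensional volumes by at most $A^{-cN^2}e^{CN^2}$. Restriction to $J$ followed by multiplication by $e^{\psi(\cdot,-1/N)}$ has norm at most $e^{NR^2}$. Thus $s_{N+1}^N\le s_1\cdots s_N\le(CA^{-c})^{N^2}$. ∎

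### 2.5. Conclusion

Normalize $\|u(\cdot,-A/N)\|_\infty=1$. The maximum principle gives $\|u(\cdot,-1/N)\|_\infty\le e^N$. Also $\|f(\cdot,-A/N)\|_2\le C$, because $N\ge A$.

Let $e_1,\dots,e_N$ be the first eigenfunctions of $HH^*$. A nontrivial combination of the $P(x_i,\cdot)$ has at most $N-1$ zeros, so by Kellogg's theorem it cannot be orthogonal on $J$ to all the $e_j$. Hence there are unique $\beta_i$ for which
$$z=P(x,\cdot)-\sum_i\beta_iP(x_i,\cdot)$$
is orthogonal on $J$ to $e_1,\dots,e_N$. By Kellogg's theorem again, $z$ has $N$ zeros in $(-R,b)$. So $z=z_{X,Y}$ for some $Y\subset(-\infty,b)$, and (8) and (9) apply.

We have
$$u(x,0)-\sum_i\beta_iu(x_i,0)=\int_{\mathbb R}z(y)u(y,-1/N)\,dy.$$
Split the integral into three parts.

- The part over $[b,\infty)$ has modulus at most $e^{-3N}$, by Lemma 1(a) and the choice of $b$.
- The part over $(-\infty,-R]$ has modulus at most $e^{-3N}$, by (9).
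- The part over $J$ has modulus at most $C\|z\|_{L^2(J)}s_{N+1}\le(C'A^{-c})^N$, by orthogonality, (9) and Lemma 3.

Choose $A$ larger than the constant in (8) and so large that $C'A^{-c}\le e^{-3}$. The total error is at most $3e^{-3N}\le e^{-N}$. This proves the estimate for $x\in(r,1]$. Reflection handles $[-1,-r)$, and the case $|x|\le r$ is trivial. ∎

## 3. Proof of Corollary B

**Part 1.** Rescale the period to $2$ and put $Q=K+\sqrt{q_0}+1/T$. The energy identity gives $\frac d{dt}\|u\|_2^2\ge-CQ^2\|u\|_2^2$. In particular $u(\cdot,0)\not\equiv0$.

Take $N=\lceil BQ\rceil$ with $B=B(\Lambda)$ large. Using (3) over a time step $N^{-2}$, we get
$$\|u(-A/N)\|_\infty\le CN^{1/2}\|u(-A/N-N^{-2})\|_2\le CN^{1/2}e^{CQ^2/N}\|u(0)\|_\infty\le\tfrac12e^N\|u(0)\|_\infty.$$
Theorem A now gives
$$\sup_{|x-x_0|\le r}|u(x,0)|\ge\tfrac12(r/2)^{AN}\|u(0)\|_\infty.$$
For small $r$, local boundedness bounds the left side by $Cr^{-3/2}\|u\|_{L^2(Q_{2r})}$. So the order of vanishing is at most $AN$.

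**Part 2.** At a zero of infinite order, let $r\to0$ and then $N\to\infty$ in Theorem A. Thus $u(\cdot,0)$ vanishes within distance $1$ of that zero, and repetition covers $\mathbb R$.

For the second assertion, fix $x_*$. Apply Theorem A to $u(x_*+\rho+\rho x,\rho^2t)$ with $\rho\ge1$, $r=1/2$ and $N=\lceil A\rho K\rceil$. This gives
$$|u(x_*,0)|\le4^{AN}O(e^{-CK\rho/2})+e^{-N}\sup|u|.$$
If $C>2A^2\log4$, the right side tends to zero as $\rho\to\infty$.

**Part 3.** Extend $u,w$ oddly and $a,v$ evenly, with period $2$. Put $\mu(t)=\|u(t)\|_\infty$ and $\mathcal O=\|u\|_{L^1(\omega\times(0,T))}$. For $N\ge CK$ and $t>A/N$, local boundedness gives $|u(\cdot,t)|\le CN^3\mathcal O$ on the middle half of $\omega$. By Theorem A there is an integer $B=B(\Lambda,\omega)$ such that
$$\mu(t)\le e^{BN}\mathcal O+e^{-N}\mu(t-A/N).$$
Applying this $2B$ times gives
$$\mu(t)\le2e^{BN}\mathcal O+e^{-2BN}\mu(t-2AB/N).$$

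We now telescope, following Lebeau–Robbiano and Miller. Put $N_j=2^jN_0$, $t_0=T$ and $t_{j+1}=t_j-2AB/N_j$. Take $N_0=\lceil C(K+1/T)\rceil$ with $C$ large, so that all $t_j\ge T/2$. Then
$$e^{-2BN_j}\mu(t_j)-e^{-2BN_{j+1}}\mu(t_{j+1})\le2e^{-BN_j}\mathcal O.$$
Since $\mu$ is bounded on $[T/2,T]$, summation gives $\mu(T)\le Ce^{2BN_0}\mathcal O$.

**Part 4.** We use the fixed-point scheme of Fernández-Cara and Zuazua. The function $g(s)=f(s)/s$ extends continuously to $0$. Fix $\eta>0$. For large $M$, the number $\kappa=\eta\log M$ exceeds $\max(1,1/T)$, and $|g|\le\kappa^2$ on $[-M,M]$.

Work on $D=(0,1)\times(0,1/\kappa)$, and let $\mathcal K=\{\zeta\in L^2(D):|\zeta|\le M\}$. For $\zeta\in\mathcal K$, consider the Dirichlet problem
$$y_t-(ay_x)_x+g(\zeta)y=h1_\omega,\qquad y(0)=y_0.$$
Apply part 3 to the time-reversed adjoint equation. The Hahn–Banach theorem then gives a control with
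$$y(1/\kappa)=0,\qquad \|h\|_\infty\le e^{C\kappa}\|y_0\|_\infty.\tag{10}$$
For every control satisfying (10), the maximum principle gives $\|y\|_\infty\le2e^{(C+1)\kappa}\|y_0\|_\infty$. This is at most $M$ if $\eta=1/(2C+2)$ and $M$ is large.

Assign to $\zeta$ the set of all states $y$ produced by controls satisfying (10). These sets are nonempty convex subsets of $\mathcal K$. Their union is relatively compact in $L^2(D)$, by the energy estimate and the Aubin–Lions lemma. The graph is closed, by weak-* compactness of the controls and dominated convergence for $g(\zeta)$. The Kakutani–Fan theorem gives a fixed point. Extend its state and control by zero up to time $T$. ∎

## 4. Proof of Theorem C

We first patch together real plane waves, at the scales of Meshkov's example. Their directions are chosen so that they cannot cancel on a whole wavelength ball. The set where the resulting function is small then has small density, and this lets us remove the error exactly on that set.

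### 4.1. Setting

Let $\Omega$ be open in $\mathbb R^n$ or in $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$. For a constant $m\ge1$ and a real $\phi\in C^\infty(\Omega)$, put
$$L=\Delta+m^2-\partial_t,\qquad\lambda=(m^2+|\nabla\phi|^2)^{1/2}.$$
Suppose $\ell>0$ is $\frac1{10}$-Lipschitz, each $B(x,4\ell(x))$ is a Euclidean ball in $\Omega$, and
$$|D^2\phi|\le\ell^{-2},\qquad\lambda\ell\ge1/\varepsilon.\tag{11}$$
Here $\varepsilon$ is a small dimensional constant, fixed in Lemma 4. The other constants in §§4.1–4.3 depend only on $n$.

On $B(x,4\ell(x))$ we have $\ell\asymp\ell(x)$, and both $\lambda$ and $\nabla\phi$ vary by $O(\varepsilon\lambda(x))$. On that ball $\phi$ differs from its linear Taylor polynomial by $O(1)$. On the smaller ball $B(x,2/\lambda(x))$ we also have $e^\phi\asymp e^{\phi(x)}$.

### 4.2. An approximate solution

Take a maximal disjoint family of balls $B(\xi_j,\ell_j/4)$, where $\ell_j=\ell(\xi_j)$. The balls $B(\xi_j,\ell_j)$ cover $\Omega$. Each tripled ball $B(\xi_j,3\ell_j)$ meets at most $J_0(n)$ tripled balls. Choose cutoffs $0\le\chi_j\le1$, equal to $1$ on $B(\xi_j,\ell_j)$ and supported in $B(\xi_j,2\ell_j)$, with $|D^i\chi_j|\le C\ell_j^{-i}$ for $i=1,2$.

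Choose unit vectors $\sigma_j$ successively so that
$$|\sigma_i\pm\sigma_j|\ge2\gamma\quad\text{whenever } i\ne j \text{ and the tripled balls meet}.$$
If $n\ge3$, require also $\sigma_j\perp\nabla\phi(\xi_j)$. In both cases a whole great circle of candidates is available. So the choice is possible for small $\gamma=\gamma(n)$, even if one further pair of opposite directions must be avoided at each step.

With $\alpha_j=\nabla\phi(\xi_j)$ and $b_j=\lambda(\xi_j)\sigma_j$, set
$$h_j=e^{\phi(\xi_j)+\alpha_j\cdot(x-\xi_j)}\cos\big(b_j\cdot(x-\xi_j)+2(\alpha_j\cdot b_j)t\big),\qquad U=\sum_j\chi_jh_j.$$
Since $|b_j|^2=|\alpha_j|^2+m^2$, we have $Lh_j=0$. If $n\ge3$, then $U$ is independent of $t$. The function $U$ has two properties.

**(U1)** $|LU|\le CWe^\phi$, where $W=\lambda/\ell$.

**(U2)** For every $(x,t)$, the function $y\mapsto e^{-\phi(x)}U(x+y/\lambda(x),t)$ is within $C\varepsilon$, in $C^1(\overline B_2)$, of the compact family $\mathcal F$ of functions
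$$\Phi(y)=e^{\alpha\cdot y}\operatorname{Re}\sum_{j=1}^{p}c_je^{i\tau_j\cdot y},$$
where $p\le J_0+1$, $|\alpha|\le1$, $|\tau_j|=1$, $|\tau_i\pm\tau_j|\ge\gamma$ for $i\ne j$, and $C^{-1}\le\max_j|c_j|\le C$.

Property (U1) follows from $L(\chi_jh_j)=2\nabla\chi_j\cdot\nabla h_j+h_j\Delta\chi_j$. For (U2), replace $\chi_j$ by $\chi_j(x)$, $\alpha_j/\lambda(x)$ by $\nabla\phi(x)/\lambda(x)$, and $b_j/\lambda(x)$ by $\sigma_j$. By §4.1 each replacement costs $O(\varepsilon)$. The resulting coefficients satisfy $|c_j|\asymp\chi_j(x)$, and some $\chi_j(x)$ equals $1$.

Every $\Phi\in\mathcal F$ is real analytic. It is nonconstant because the exponents $\alpha\pm i\tau_j$ are distinct and nonzero. Thus the zero sets of $\Phi$ and $\nabla\Phi$ have measure zero. Compactness of $\mathcal F$ in $C^1(\overline B_2)$ gives
$$\sup_{\Phi\in\mathcal F}\big|\{y\in B_2:\min(|\Phi|,|\nabla\Phi|)\le\delta\}\big|\longrightarrow0\quad\text{as }\delta\to0.\tag{12}$$

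### 4.3. Exact correction

**Lemma 4.** Let $W=\min(\lambda/\ell,W_0)$ for a constant $W_0\in(0,\infty]$. Suppose a smooth real function $U$ satisfies (U1) with this $W$, and (U2). If $\varepsilon$ is small enough, there are smooth real $u,\hat v,\hat w$ on $\Omega\times\mathbb R$ with
$$Lu=\hat vu=\hat w\cdot\nabla u,\qquad|\hat v|\le CW,\qquad|\hat w|\le CW/\lambda,$$
$$|u|+|\nabla u|/\lambda\le Ce^\phi,\qquad\sup_{B(x,2/\lambda(x))}|u(\cdot,t)|\ge ce^{\phi(x)}.\tag{13}$$
If $U$ is independent of time, so are $u,\hat v,\hat w$.

*Proof.* Let $E$ be the heat kernel multiplied by a cutoff that is supported in $B_1\times(-1,1)$ and equals $1$ near the origin. Then $(\partial_t-\Delta)E=\delta_0-\kappa$ with $\kappa\in C_c^\infty$. Write $E_\lambda(x,t)=\lambda^nE(\lambda x,\lambda^2t)$ and $\kappa_\lambda(x,t)=\lambda^{n+2}\kappa(\lambda x,\lambda^2t)$. Define
$$Sg(x,t)=\iint E_{\lambda(y)}(x-y,t-s)g(y,s)\,dy\,ds,$$
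$$\mathcal Tg(x,t)=m^2Sg(x,t)+\iint\kappa_{\lambda(y)}(x-y,t-s)g(y,s)\,dy\,ds.$$
The scale depends only on the integration variable, so the identity
$$LSg=-g+\mathcal Tg\tag{14}$$
is exact.

Use the variables $y'=\lambda(x)(y-x)$ and $s'=\lambda(x)^2(t-s)$. In them, the kernels of $\mathcal T$, $\lambda^2S$ and $\lambda\nabla S$ are dominated by one fixed integrable function on $B_2\times(0,4)$. This uses $m\le\lambda$ and the local integrability of the heat kernel and its spatial gradient. With the norm $\|g\|_*=\sup|g|/(We^\phi)$, it follows that
$$|Sg|+|\nabla Sg|/\lambda\le C\|g\|_*W\lambda^{-2}e^\phi\le C\varepsilon\|g\|_*e^\phi.\tag{15}$$

Let
$$Z=\{\min(|U|,|\nabla U|/\lambda)\le2\delta e^\phi\}.$$
By (U2) and (12), the measure of the rescaled set $Z$ in $B_2\times(0,4)$ tends to zero as $\delta\to0$, uniformly in $(x,t)$ and in $\varepsilon\le\delta$. By absolute continuity of the integral, we can fix $\delta=\delta(n)$ so that
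$$\|\mathcal Tg\|_*\le\tfrac12\|g\|_*\quad\text{whenever $g$ vanishes outside }Z.$$

Take a smooth function $0\le\beta\le1$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$\theta=\beta\Big(\frac{|U|}{\delta e^\phi}\Big)\,\beta\Big(\frac{|\nabla U|}{\delta\lambda e^\phi}\Big).$$
Then $1-\theta$ vanishes outside $Z$. The contraction principle, applied to continuous functions of finite norm vanishing outside $Z$, gives a solution of
$$g=(1-\theta)(LU+\mathcal Tg),\qquad\|g\|_*\le C.$$
The $\kappa$-integral is smooth, so (14) and interior parabolic regularity show by bootstrapping that $g$ and $Sg$ are smooth.

Set $u=U+Sg$. By (14),
$$Lu=\theta\,(LU+\mathcal Tg),\qquad\text{so}\qquad|Lu|\le C\theta We^\phi.\tag{16}$$
Now choose $\varepsilon$ small compared with $\delta$. By (15), on the support of $\theta$ we have $|u|\ge\delta e^\phi/2$ and $|\nabla u|\ge\delta\lambda e^\phi/2$. Hence
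$$\hat v=\frac{Lu}{u},\qquad\hat w=\frac{(Lu)\nabla u}{|\nabla u|^2},$$
extended by zero off that support, are smooth and obey the stated bounds.

The estimates (13) follow from (U2) and (15). The construction commutes with time translations, which gives the last assertion. ∎

The function $u$ therefore solves both of the equations
$$u_t-\Delta u=(m^2-\hat v)u,\qquad u_t-\Delta u=-\hat w\cdot\nabla u+m^2u.\tag{17}$$

### 4.4. Proof of part 2

Take $\Omega=\mathbb R^n$, $\phi=-(1+|x|^2)^{2/3}$ and $\ell=c(1+|x|^2)^{1/6}$. The hypotheses of §4.1 hold for small $c$ and then large $m$. Since $\lambda/\ell$ is bounded, Lemma 4 and the first equation in (17) give the first example.

For the second, take $\phi=-|x|^2$, $\ell=1/2$ and $m$ large. Then $|\hat w|\le C/\ell$ is bounded, and we use the second equation in (17). ∎

### 4.5. Proof of part 1

Represent $\mathbb T^n$ by $[-\pi,\pi]^n$, write $x_1+ix_2=re^{i\vartheta}$, and let $\Omega=\{r>0\}$. We first fix $m$ large, depending only on $n$. Then $k\ge m^2$ is any sufficiently large integer.

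**The weight.** Fix a smooth cutoff $0\le\eta\le1$ with $\eta=1$ for $r\le1$ and $\eta=0$ for $r\ge2$. Put $\Theta(s)=s/k+\arctan(s/m)$, and define $\phi=\phi(r)$ by
$$\Theta(\phi'(r))=\eta(r)\Theta(k/r),\qquad\phi=0\ \text{ for } r\ge2.$$
Then $0\le\phi'\le k/r$, and $e^\phi=c_kr^k$ for $r\le1$ with a constant $c_k>0$.

For $r\ge1$, differentiation gives $|\phi''|(1/k+m/\lambda^2)\le C$. The same bound holds with $\phi'/r$ in place of $\phi''$, since $\phi'\le k$ and $m\phi'\le\lambda^2$. For $r\le1$ we have $|D^2\phi|=k/r^2\le\lambda^2/k$. With $\bar r=\min(r,1)$, we obtain
$$|D^2\phi|\le C\min(k/\bar r^2,\ \lambda^2/m).\tag{18}$$

Set
$$\ell=c\max\big(\bar r/\sqrt k,\ \sqrt m/\lambda\big)$$
with $c$ a small absolute constant. By (18), $|\nabla(1/\lambda)|\le C/m$, so $\ell$ is $\frac1{10}$-Lipschitz. Moreover $\ell\le c$ everywhere, $\ell=cr/\sqrt k$ for $r\le1$, and $\lambda\ell\ge c\sqrt m$. So the hypotheses of §4.1 hold for large $m$.

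By (18) we also have $(\log\lambda)'=\phi'\phi''/\lambda^2\ge-\phi'$. Thus $\lambda e^\phi$ is nondecreasing in $r$, and
$$\lambda e^\phi\le m.\tag{19}$$

**The approximate solution.** In §4.2, keep only the terms whose balls $B(\xi_j,\ell_j)$ meet $\{r\ge1/2\}$. They are supported in $\{r>1/4\}$, where $\lambda\le Ck$ and $1/\ell\le C\sqrt k$. Add the term $\chi_0h_0$, where
$$h_0=c_kr^k\cos k\vartheta$$
and $\chi_0$ is a fixed cutoff equal to $1$ for $r\le1/2$ and to $0$ for $r\ge3/4$. Let $\sigma_0=r\nabla\vartheta$. For centres with $r(\xi_j)<1$, impose the extra condition $|\sigma_j\pm\sigma_0(\xi_j)|\ge2\gamma$.

Since $h_0$ is harmonic, $|L(\chi_0h_0)|\le C(k+m^2)e^\phi$. Also $\lambda/\ell\ge k^{3/2}$ for $r\le1$. So (U1) holds with $W=\min(\lambda/\ell,k^{3/2})$.

To check (U2), write $h_0=\operatorname{Re}e^{\phi+ik\vartheta}$ on $r\le1$. The exponent has Hessian $O(k/r^2)=O(\lambda^2/k)$, and $k\nabla\vartheta/\lambda=\sigma_0+O(m^2/k^2)$. On each retained tripled ball centred in $\{r<1\}$, the vector $\sigma_0$ varies by $O(k^{-1/2})$. For large $k$, the added term is therefore one more wave with a separated direction. At every point some cutoff still equals $1$. Hence (U2) holds with constants depending only on $n$.

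**The solution.** Lemma 4 gives $u$ satisfying (17), with
$$|\hat v|\le Ck^{3/2},\qquad|\hat w|\le C\min(1/\ell,\ k^{3/2}/\lambda)\le C\sqrt k.$$
The last inequality uses $1/\ell\le C\sqrt k$ for $r\ge1$ and $\lambda\ge k$ for $r\le1$.

By (13), $u=O(r^k)$ and $\nabla u=O(r^{k-1})$ as $r\to0$, uniformly in the other variables. For $r<1/4$ we have $U=h_0$, so $\theta$ has bounded derivatives at scale $1/\lambda$. Interior Schauder estimates for (16) at that scale give $|D^2u|+|u_t|=O(r^{k-2})$. Extending $u,\hat v,\hat w$ by zero to $\{r=0\}$ thus gives a classical solution on $\mathbb T^n\times\mathbb R$. It vanishes to order at least $k$ at every $(0,t)$.

By (13) and (19), $|\nabla u|\le Cm$ everywhere. By (13), applied where $\phi=0$, we have $\sup|u(\cdot,t)|\ge c$ for every $t$. These two bounds give $\|u(t)\|_2\ge c'$. So the Dirichlet quotient is bounded independently of $k$ and $t$.

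Finally take $k=\lfloor c\max(M_0^{2/3},M_1^2)\rfloor$ with $c$ small. Use the first equation in (17) if $M_0^{2/3}\ge M_1^2$, and the second otherwise. ∎

**Remark.** The scaling argument of Duyckaerts, Zhang and Zuazua now shows that Corollary B(3) fails for real scalar equations in every dimension $n\ge2$. Let $D$ be a bounded smooth domain with $0\in D\setminus\overline\omega$, and let $u$ be the first example in Theorem C(2).

The function $u(\rho x,\rho^2t)$ has potential bounded by $M=C\rho^2$. It is $O(e^{-cM^{2/3}})$ on $\omega\cup\partial D$, and by (13) its supremum in $D$ is bounded below at every time. By the maximum principle, the Dirichlet solution with the same initial datum differs from it by $O(e^{MT-cM^{2/3}})$. For $T=c'M^{-1/3}$ and large $M$, the observability constant is therefore at least $e^{c''M^{2/3}}$.

## References for the quoted tools

1. D. G. Aronson, *Non-negative solutions of linear parabolic equations*, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607–694.
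2. S. Karlin and J. McGregor, *Coincidence probabilities*, Pacific J. Math. 9 (1959), 1141–1164.
3. O. D. Kellogg, *Orthogonal function sets arising from integral equations*, Amer. J. Math. 40 (1918), 145–154. See also F. Gantmacher and M. Krein, *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, Chapter IV.
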